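\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,esint}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Bernoulli Problem in Linear Elasticity]{A Modica Inequality and Liouville Theorems for the Bernoulli Problem in Linear Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove a sharp pointwise gradient inequality for entire minimizers of the Alt--Caffarelli functional of isotropic elasticity, although the Lam\'e system has no comparison principle. The inequality makes the symmetric part of a modified energy-momentum tensor nonnegative. It follows that a nontrivial Lipschitz entire minimizer is one-dimensional if it vanishes on a half-space of $\R^3$, or on any sector of $\R^2$. As a consequence, the free boundary is analytic at every point with an exterior ball, and in the plane at every point with an exterior cone. The same holds for the sets minimizing the first Lam\'e eigenvalue. The results cover Poisson ratios up to $0.396$ in dimension two and up to $0.302$ in dimension three.
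\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
After division by the shear modulus, the equilibrium equations of an isotropic elastic body read
\begin{equation}\label{eq.lame}
\Delta u+\alpha\nabla(\nabla\cdot u)=0,\qquad \alpha=\frac{1}{1-2\nu}>0,
\end{equation}
where $u$ takes values in $\R^d$, $d\ge2$, and $\nu$ is the Poisson ratio. If the body is clamped along an unknown boundary and its volume is penalized, one is led to the functional
\begin{equation}\label{def.J}
J(u;B)=\int_B\Big(|\nabla u|^2+\alpha(\nabla\cdot u)^2+\one_{\{u\ne0\}}\Big).
\end{equation}
We write $\Omega=\{u\neq0\}$ and $Z=\{u=0\}$, denote the interior of $Z$ by $Z^\circ$, and call $\partial\Omega$ the free boundary.

For scalar $u$ and $\alpha=0$, this is the problem of Alt and Caffarelli \cite{AC}. Its theory rests on the comparison principle and on the monotonicity formula of Weiss \cite{We}. One of its central results is that a qualitative geometric assumption already forces smoothness: Lipschitz free boundaries are regular \cite{Ca}. The vectorial problem with $\alpha=0$ was treated in \cite{CSY,KL,MTV}. There each component is harmonic in $\Omega$, and the scalar tools remain available.

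For $\alpha>0$ the comparison principle fails, and we know of no formula of Weiss type. Henrot, Lemenant and Privat \cite{HLP} proved that the first Dirichlet eigenvalue of the Lam\'e system has a minimizer among sets of given volume, and that it is open for $d\le3$. Frank \cite{Fr} proved openness in all dimensions. The optimal regularity of solutions of vectorial and higher order Bernoulli problems is studied by De Philippis, Hirsch and Nahon \cite{DHN}. Concerning the free boundary itself, the closest work is that of Lamboley and Nahon \cite{LN} on a planar fourth order problem related to the incompressible limit $\alpha=\infty$. That problem has a monotonicity formula, and its homogeneous solutions include a corner of opening about $1.43\pi$. Sharp tips also appear in the conjectured body of least drag in Stokes flow \cite{Pi}.

It is therefore natural to ask whether free boundaries in compressible elasticity can have corners or other singularities that are visible from the zero set. Without a monotonicity formula, blow-up limits need not be homogeneous, so the question requires a Liouville theorem for general entire minimizers. We prove such theorems for an explicit range of Poisson ratios.

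\subsection{Entire minimizers}
We first fix the class of solutions.

\begin{definition}\label{def.almost}
A function $u\in H^1_{\rm loc}(U;\R^d)$ is an \emph{almost minimizer} in $U$ with constant $K\ge0$ if
\[
J(u;B_r(x))\le J(v;B_r(x))+Kr^{d+1/2}
\]
whenever $B_r(x)\Subset U$ and $v-u\in H^1_0(B_r(x);\R^d)$. It is a \emph{minimizer} if $K=0$. An \emph{entire minimizer} is a globally Lipschitz minimizer in $\R^d$.
\end{definition}

Almost minimizers are locally Lipschitz, and their blow-up limits are entire minimizers; see Section 2. Put
\begin{equation}\label{def.const}
\kappa=1+\alpha,\qquad\gamma=\frac{\alpha}{\alpha+2},\qquad k=\kappa\gamma,
\end{equation}
and define
\begin{equation}\label{def.P}
\begin{aligned}
Q(M)&=|M|^2+\gamma\tr(M^2)+k(\tr M)^2,\\
P&=Q(\nabla u)+2k\,u\cdot\nabla(\nabla\cdot u).
\end{aligned}
\end{equation}
The form $Q$ is positive definite; it is the energy associated with the classical pseudo-stress. A \emph{half-space solution} is a function $a(x\cdot n-h)^+$ with $h\in\R$, $|n|=1$ and $Q(a\otimes n)=|a|^2+\alpha(a\cdot n)^2=1$.

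Our hypothesis on the material is
\begin{equation}\label{cond}
\chi:=\frac{1+\alpha}{2(d-1)}+\frac{(d-2-d\alpha)^2}{2d(d+2)(d-1)}+\frac1d+\frac{\alpha(1-\alpha)}2>0.
\end{equation}
It holds in every dimension if $\alpha\le1$. One has $\chi=1+\alpha-\alpha^2/4$ for $d=2$ and $\chi=(12+13\alpha-7\alpha^2)/20$ for $d=3$. Thus (\ref{cond}) means
\[
\nu<\frac{3-\sqrt2}{4}=0.396\ldots\quad(d=2),\qquad
\nu<\frac{37-\sqrt{505}}{48}=0.302\ldots\quad(d=3).
\]

\begin{theorem}\label{thm.modica}
Assume (\ref{cond}). If $u$ is an entire minimizer with $|Z|>0$, then
\begin{equation}\label{est.modica}
Q(\nabla u)+2k\,u\cdot\nabla(\nabla\cdot u)\le1\qquad\text{in }\Omega.
\end{equation}
\end{theorem}

Half-space solutions give equality in (\ref{est.modica}). For $\alpha=0$ the inequality becomes $|\nabla u|\le1$, the free boundary version of Modica's estimate \cite{Mo}. Such estimates can fail for systems even when the principal part is the Laplacian \cite{Sm}. Theorem \ref{thm.modica} has the following geometric consequences.

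\begin{theorem}\label{thm.liouville}
Assume (\ref{cond}), and let $u\not\equiv0$ be an entire minimizer.
\begin{itemize}
\item[(i)] If $d\le3$ and $u$ vanishes on a half-space, then $u$ is a half-space solution.
\item[(ii)] If $d=2$, every connected component of $Z^\circ$ is convex.
\item[(iii)] If $d=2$ and $u$ vanishes on an infinite sector of positive opening, then $u$ is a half-space solution.
\end{itemize}
\end{theorem}

\begin{remark}
The sector in (iii) cannot be replaced by the inside of a parabola. Up to a null Lagrangian, the integrand of $J$ is $\frac12|\nabla u-\nabla u^T|^2+\kappa(\nabla\cdot u)^2+\one_\Omega$, which is at least $2\sqrt\kappa\,\nabla\cdot u$. Equality holds for $u=\kappa^{-1/2}\nabla v$, where $v\geq0$ is a convex entire solution of the obstacle problem $\Delta v=\one_{\{v>0\}}$ with nonempty zero set. These functions are therefore entire minimizers, and their zero sets include ellipsoids and paraboloids.
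\end{remark}

\subsection{Regularity of the free boundary}
A point $x\in\partial\Omega$ is called \emph{regular} if, near $x$, the set $\Omega$ is one side of a $C^{1,1/4}$ graph. For minimizers the graph is then analytic (Lemma \ref{lem.analytic}). The next theorem says that flatness from one side suffices.

\begin{theorem}\label{thm.onesided}
Let $d\le3$ and assume (\ref{cond}). For every $L$ there is $\delta=\delta(\alpha,L)>0$ with the following property. If $u$ is an $L$-Lipschitz almost minimizer in $B_1$ with $K\le\delta$, if $0\in\partial\Omega$, and if
\[
|\Omega\cap B_1\cap\{x_d<0\}|\le\delta,
\]
then $0$ is regular. In particular, for any almost minimizer, every point of $\partial\Omega$ lying on the boundary of a ball contained in $Z$ is regular, and the regular points form a relatively open dense subset of $\partial Z^\circ$.
\end{theorem}

Nothing is assumed about $\Omega$ in the upper half of the ball, where a priori the zero set could have holes and spikes at all scales. In the plane, a much weaker condition is enough.

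\begin{definition}
A point $x\in\partial\Omega$ is \emph{accessible} if there are $c>0$ and a continuous curve $\sigma$ on $[0,1]$ with $\sigma(0)=x$ such that $\sigma(t)\ne x$ and $B_{c|\sigma(t)-x|}(\sigma(t))\subset Z$ for all $t>0$.
\end{definition}

\begin{theorem}\label{thm.plane}
Let $d=2$ and assume (\ref{cond}). Every accessible free boundary point of an almost minimizer is regular.
\end{theorem}

The vertex of any finite cone contained in $Z$ is accessible. Hence, for minimizers in the plane, $\partial\Omega$ is analytic wherever $\Omega$ is a Lipschitz domain, and there is no analogue of the corner of \cite{LN}.

We apply these results to the first Lam\'e eigenvalue
\[
\Lambda(O)=\min\Big\{\int\big(|\nabla v|^2+\alpha(\nabla\cdot v)^2\big):\ v\in H^1_0(O;\R^d),\ \int|v|^2=1\Big\}.
\]

\begin{theorem}\label{thm.eigen}
Let $d\le3$ and assume (\ref{cond}). Let $O$ minimize $\Lambda$ among quasi-open sets of given measure, and let $u$ be a first eigenfunction. Then $\Omega=\{u\ne0\}$ is a bounded open set that agrees with $O$ up to a null set. Its boundary is analytic near every point that has an exterior touching ball, and hence on a relatively open dense subset of $\partial\overline\Omega$. If $d=2$, it is analytic near every accessible point.
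\end{theorem}

\begin{remark}
These theorems fall short of a complete regularity theory. We do not prove that $\Omega$ has finite perimeter, and we give no bound on the dimension of the set of non-regular points. We also do not know whether (\ref{cond}) is necessary. It enters only through Lemma \ref{lem.sub}.
\end{remark}

\subsection{New ingredients of the proofs}
For a solution of (\ref{eq.lame}), the Laplacian of $|\nabla u|^2$ contains third derivatives. They can be cancelled by a multiple of $u\cdot\nabla(\nabla\cdot u)$, following Miranda's treatment of biharmonic functions \cite{Mi}. Since any multiple of a null Lagrangian may be added to the energy, this gives a one-parameter family of candidates for $P$.

The choice (\ref{def.P}) is singled out by a conservation law. With $M=\nabla u$ and $g=\nabla\cdot u$, set
\begin{equation}\label{def.T}
\begin{aligned}
\T={}&(1-P)I+2\big(|M|^2I-M^TM\big)\\
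&+2\gamma(M-gI)(M-gI)^T-2\gamma(u\cdot\nabla)(M-M^T)
\end{aligned}
\end{equation}
in $\Omega$, and $\T=0$ in $Z$. We show that $\T$ is divergence free in all of $\R^d$, across the free boundary. The second and third terms are nonnegative matrices and the last is antisymmetric. Thus (\ref{est.modica}) makes the symmetric part of $\T$ nonnegative. For $\alpha=0$, $\T$ is the usual energy-momentum tensor, whose relation to Modica's estimate is discussed in \cite{Al}.

The conservation law is used twice. First, it replaces the boundary condition in the maximum principle for $P$, since nothing is known about $\partial\Omega$ at that stage. Second, once its sign is known, suitable test fields give Theorem \ref{thm.liouville}. A scalar counterpart of part (i), for solutions with $|\nabla u|\le1$, is \cite[Theorem 15]{HLSWW}.

To pass from Theorem \ref{thm.liouville} to regularity, we need to know that an almost minimizer close to a half-space solution has a smooth free boundary. This statement is only a tool here. We prove it in Section 4 because we know of no published version that covers (\ref{def.J}). The proof is an excess decay argument; see \cite{ASW,LN} for variational arguments in related problems. It encloses $\Omega$ in a more regular domain and controls the error by the measure of the gap, a device used for rough fixed boundaries in \cite{GZ}.

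\subsection{Organization of the paper}
Section 2 collects the basic estimates. In Section 3 we establish the conservation law and prove Theorem \ref{thm.modica} and Theorem \ref{thm.liouville}(i), (ii). Section 4 treats flat free boundaries. The remaining statements are proved in Section 5.

\section{Almost Minimizers and Basic Estimates}

The results of this section hold for all $\alpha>0$ and $d\ge2$. We use the convention $(\nabla u)_{ij}=\partial_ju^i$, take divergences of matrices row by row, and sum over repeated indices. The constants in (\ref{def.const}) satisfy
\begin{equation}\label{eq.const}
k+\gamma=\alpha,\qquad\alpha(1+\gamma)=2k,\qquad\alpha(1-\gamma)=2\gamma.
\end{equation}
Hence $Q(M)-|M|^2-\alpha(\tr M)^2=\gamma(\tr(M^2)-(\tr M)^2)$ is a null Lagrangian. We may therefore use $Q(\nabla u)+\one_\Omega$ as the integrand of $J$ in Definition \ref{def.almost}. The rescaled function $u(x+r\,\cdot)/r$ is an almost minimizer with constant $Kr^{1/2}$, and the problem is invariant under $u\mapsto R^Tu(R\,\cdot)$ for orthogonal $R$.

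The \emph{replacement} of $u$ in a ball $B_r$ is the solution $v$ of (\ref{eq.lame}) with $v-u\in H^1_0(B_r)$. Using it as a competitor gives
\begin{equation}\label{est.repl}
\int_{B_r}Q(\nabla u-\nabla v)\le|Z\cap B_r|+Kr^{d+1/2}.
\end{equation}
In particular, a minimizer solves (\ref{eq.lame}), and is analytic, in any open set in which $Z$ has measure zero.

\subsection{Lipschitz and density estimates}
We claim no novelty for the Lipschitz bound; compare \cite{DHN}. The short proof below follows the dichotomy of \cite{DT,DS}.

\begin{lemma}\label{lem.lip}
If $u\in H^1(B_1)$ is an almost minimizer with $K\le1$, then
\[
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\big(1+\|\nabla u\|_{L^2(B_1)}\big).
\]
\end{lemma}

\begin{proof}
Fix $x\in B_{1/2}$. Let $m_r$ be the mean of $\nabla u$ over $B_r(x)$, and let $o_r^2$ be the mean of $|\nabla u-m_r|^2$. Since $\nabla u=0$ a.e.\ in $Z$, the density of $Z$ in $B_r(x)$ is at most $\min\{1,o_r^2/|m_r|^2\}$. By (\ref{est.repl}) and interior estimates for the replacement,
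\begin{equation}\label{est.osc}
o_{\theta r}\le C\theta\,o_r+C\theta^{-d/2}\big(\min\{1,o_r/|m_r|\}+r^{1/4}\big).
\end{equation}
Fix $\theta$ with $C\theta\le1/4$, and consider the radii $r=\theta^i/2$. Along them, $o_r\le N:=C(1+\|\nabla u\|_{L^2(B_1)})$. Moreover, there is $C_0$ such that $o_{\theta r}\le o_r/2+Cr^{1/4}$ whenever $|m_r|\ge C_0$. So the sum of $o_r$ over any run of consecutive radii with $|m_r|\ge C_0$ is at most $CN$. As $|m_{\theta r}-m_r|\le Co_r$, all the $m_r$ are bounded by $CN$. The Lebesgue differentiation theorem finishes the proof.
\end{proof}

From now on, constants may depend on $d$, $\alpha$ and a bound $L$ for the Lipschitz constant.

\begin{lemma}\label{lem.density}
There is $c_0>0$ such that, if $u$ is an $L$-Lipschitz almost minimizer in $B_r(x)$ with $Kr^{1/2}\le c_0^2$ and $x\in\overline\Omega$, then $|\Omega\cap B_r(x)|\ge c_0|B_r|$. In particular $|\partial\Omega|=0$.
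\end{lemma}

\begin{proof}
Let $V(\rho)$ be the density of $\Omega$ in a ball $B_\rho(y)\Subset B_r(x)$, and suppose $0<V=V(\rho)\le c_0$. Every point of this ball is within $CV^{1/d}\rho$ of $Z$, so $|u|\le CV^{1/d}\rho$ there. Divide $B_\rho(y)\setminus B_{\rho/2}(y)$ into $N=\lfloor V^{-1/d}\rfloor$ annuli of equal width. One of them meets $\Omega$ in measure at most $V|B_\rho|/N$. Cutting $u$ off across that annulus gives a competitor with gradient bounded by $C$, which vanishes on $Z$ and on the ball enclosed by the annulus. Hence
\[
V(\rho/2)\le CV^{1+1/d}+Cc_0^2\le c_0
\]
if $c_0$ is small. By iteration $V(2^{-i}\rho)\le c_0<1$ for all $i$, so $y$ is not in the open set $\Omega$. If the asserted bound failed, this would apply to all $y$ near $x$, contradicting $x\in\overline\Omega$. Finally, no point of $\partial\Omega\subset Z$ is a density point of $Z$, so $|\partial\Omega|=0$.
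\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem.compact}
Let $u_j$ be $L$-Lipschitz almost minimizers in $U$ with $K_j\to0$, and let $u_j\to u$ locally uniformly. Then $u$ is a minimizer, $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$, and $\one_{\Omega_j}\to\one_\Omega$ in $L^1_{\rm loc}$. Moreover, $u_j$ vanishes on any given compact subset of $Z^\circ$ for large $j$. Equivalently, limits in $U$ of points of $\overline{\Omega_j}$ lie in $\overline\Omega$.
\end{lemma}

\begin{proof}
Let $B_r\Subset B_s\Subset U$ be concentric and $v\in u+H^1_0(B_r)$. Let $\zeta$ be a cut-off function in $B_s$ equal to $1$ on $B_r$. Compare $u_j$ with $v+(1-\zeta)(u_j-u)$, whose gradient is at most $L+1$ in $B_s\setminus B_r$ for large $j$. Letting $j\to\infty$ and then $s\downarrow r$, we get
\[
\limsup_{j\to\infty}J(u_j;B_r)\le J(v;B_r).
\]
Both terms of $J$ are lower semicontinuous, so $u$ is a minimizer. The choice $v=u$ shows that both terms converge. Since $Q$ is positive definite and $\one_\Omega\le\liminf\one_{\Omega_j}$, this gives the two strong convergences. The last assertion then follows from Lemma \ref{lem.density}.
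\end{proof}

\begin{lemma}\label{lem.fill}
Let $u_j$ be $L$-Lipschitz minimizers in $B_4$ that converge uniformly to an affine map with gradient $M_0$. If $Q(M_0)>1$, then $|Z_j\cap B_2|=0$ for large $j$.
\end{lemma}

\begin{proof}
Choose $q>1$ and $\e>0$ such that $Q(M)\ge q$ when $|M-M_0|\le2\e$. For $i\ge1$, put $\rho_i=2+1/i$ and $z_i=|Z_j\cap B_{\rho_i}|$, and let $v_i$ be the replacement of $u_j$ in $B_{\rho_i}$. By Lemma \ref{lem.compact}, $z_1\to0$ as $j\to\infty$, and $|\nabla v_1-M_0|\le\e$ in $B_{\rho_2}$ for large $j$.

We claim that $|\nabla v_i-M_0|\le2\e$ in $B_{\rho_{i+1}}$ for all $i$. Suppose this holds up to the index $i$. Restricting the integral in (\ref{est.repl}) to $Z_j\cap B_{\rho_{l+1}}$ gives $qz_{l+1}\le z_l$ for $l\le i$. By (\ref{est.repl}) again and interior estimates,
\[
\sup_{B_{\rho_{l+2}}}|\nabla v_{l+1}-\nabla v_l|\le Cl^d\sqrt{z_l}\le Cl^dq^{-(l-1)/2}\sqrt{z_1},\qquad l\le i.
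\]
The sum of the right-hand side over all $l\geq1$ is less than $\e$ for large $j$, which proves the claim. Hence $z_i\to0$ as $i\to\infty$.
\end{proof}

\section{The Modica Inequality and Its Consequences}

In this section we write $M=\nabla u$, $g=\nabla\cdot u$ and $\omega=M-M^T$. For a solution of (\ref{eq.lame}),
\begin{equation}\label{eq.basic}
\Delta g=0,\qquad\Delta M=-\alpha\nabla^2g,\qquad\kappa\nabla g+\nabla\cdot\omega=0.
\end{equation}

\subsection{A subharmonic function}

\begin{lemma}\label{lem.sub}
Assume (\ref{cond}). There is $c=c(d,\alpha)>0$ such that every solution of (\ref{eq.lame}) satisfies $\Delta P\ge c|\nabla^2u|^2$.
\end{lemma}

\begin{proof}
By (\ref{eq.basic}),
\begin{align*}
\tfrac12\Delta Q(M)&=\sum_lQ(\partial_lM)-\alpha(1+\gamma)M:\nabla^2g,\\
\Delta(k\,u\cdot\nabla g)&=2k\,M:\nabla^2g-k\alpha|\nabla g|^2.
\end{align*}
The terms with $\nabla^2g$ cancel by (\ref{eq.const}). Write $M=A+Y+\frac gdI$, with $A$ antisymmetric and $Y$ symmetric and trace free. Then
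\[
Q(M)=(1-\gamma)|A|^2+(1+\gamma)|Y|^2+\Big(\frac{1+\gamma}d+k\Big)g^2.
\]
Since $(1-\gamma)\kappa=1+\gamma$, we obtain
\begin{equation}\label{eq.DP}
\frac{\Delta P}{2(1+\gamma)}=\frac1\kappa|\nabla A|^2+|\nabla Y|^2+\Big(\frac1d+\frac{\alpha(1-\alpha)}2\Big)|\nabla g|^2.
\end{equation}

For a unit vector $\xi$ we have $\xi\cdot(\nabla\cdot A)=\sum_l\partial_lA:(\xi\otimes e_l)$, and likewise for $Y$. The squared norms of the antisymmetric parts of the matrices $\xi\otimes e_l$ add up to $\frac{d-1}2$. Those of their symmetric trace-free parts add up to $\frac{(d+2)(d-1)}{2d}$. By the Cauchy--Schwarz inequality,
\[
|\nabla A|^2\ge\frac2{d-1}|\nabla\cdot A|^2,\qquad|\nabla Y|^2\ge\frac{2d}{(d+2)(d-1)}|\nabla\cdot Y|^2.
\]
The system gives $\nabla\cdot A=-\frac\kappa2\nabla g$ and $\nabla\cdot Y=\frac{d-2-d\alpha}{2d}\nabla g$. So the right-hand side of (\ref{eq.DP}) is at least $\chi|\nabla g|^2$. Thus $\Delta P$ controls $|\nabla g|^2$, and then by (\ref{eq.DP}) it also controls $|\nabla A|^2+|\nabla Y|^2$.
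\end{proof}

\subsection{A conservation law}

\begin{lemma}\label{lem.cons}
Let $u$ be an entire minimizer with $Z\ne\emptyset$. Then the tensor $\T$ in (\ref{def.T}) is bounded, and
\begin{equation}\label{eq.cons}
\int_{\R^d}\T:\nabla X=0
\end{equation}
for every compactly supported Lipschitz vector field $X$.
\end{lemma}

\begin{proof}
In $\Omega$ we have $|u|\le L\dist(\cdot,Z)$ and $|\nabla^2u|\le C/\dist(\cdot,Z)$. Hence $\T$ is bounded, and we may assume that $X$ is smooth. Put $S=\nabla X$. We exhibit three divergence-free tensors.

First, comparing $u$ with $u\circ(\mathrm{id}+tX)^{-1}$ in (\ref{def.J}) gives $\int T:S=0$, where
\[
T=\big(\one_\Omega+|M|^2+\alpha g^2\big)I-2M^TM-2\alpha gM^T.
\]

Second, the tensor
\[
N=(M^T)^2-gM^T+\tfrac12\big(g^2-\tr(M^2)\big)I
\]
is divergence free for every smooth map, by direct differentiation. By approximation, $\int N:S=0$.

Third, if $f$ is any entry of $M$, then $fu^i$ has bounded gradient in $\Omega$ and tends to zero at $\partial\Omega$. Its extension by zero is therefore Lipschitz, and such products may be integrated by parts in $\Omega$ without boundary terms. Using $\partial_jS_{ji}=\partial_i\tr S$ and $\partial_lS_{ji}=\partial_iS_{jl}$, we find
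\begin{align*}
\int_\Omega\partial_jg\,S_{ji}u^i&=-\int_\Omega gM^T:S-\int_\Omega g\,u\cdot\nabla\tr S\\
&=\int_\Omega\big(-gM^T+(u\cdot\nabla g+g^2)I\big):S,\\
\int_\Omega\partial_l\omega_{jl}\,S_{ji}u^i&=-\int_\Omega\omega M^T:S-\int_\Omega\omega:(u\cdot\nabla)S\\
&=\int_\Omega\big(-\omega M^T+(u\cdot\nabla)\omega+g\omega\big):S.
\end{align*}
By the last equation in (\ref{eq.basic}), it follows that $\int_\Omega R:S=0$, where
\[
R=\kappa gM^T+\omega M^T-g\omega-(u\cdot\nabla)\omega-\kappa(u\cdot\nabla g+g^2)I.
\]

The tensors $T$ and $N$ vanish a.e.\ in $Z$. In $\Omega$,
\begin{align*}
R+N={}&\alpha gM^T+MM^T-g\omega-(u\cdot\nabla)\omega\\
&-\Big(\kappa\,u\cdot\nabla g+(\kappa-\tfrac12)g^2+\tfrac12\tr(M^2)\Big)I.
\end{align*}
Using $\alpha(1-\gamma)=2\gamma$ and $\alpha=k+\gamma$, we conclude that
\begin{align*}
T+2\gamma(R+N)={}&\big(1-P+2|M|^2+2\gamma g^2\big)I-2M^TM\\
&+2\gamma\big(MM^T-g(M+M^T)\big)-2\gamma(u\cdot\nabla)\omega.
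\end{align*}
The right-hand side is $\T$.
\end{proof}

Write $x=(x',x_d)$ and let $\nabla'$ be the gradient in $x'$. The vector $(M-gI)^Te_d=\nabla u^d-ge_d$ involves only entries of $\nabla'u$. Hence, in $\Omega$,
\begin{equation}\label{est.Tdd}
\begin{aligned}
\T_{dd}&=1-P+2|\nabla'u|^2+2\gamma|\nabla u^d-ge_d|^2,\\
|\T_{dl}|&\le C\big(|\nabla'u|+|u||\nabla^2u|\big),\qquad l<d.
\end{aligned}
\end{equation}

\subsection{The gradient bound}
Let $\Sigma$ be the closure of $Z^\circ$. Since $Z\setminus\Sigma\subset\partial\Omega$ is a null set, an entire minimizer solves (\ref{eq.lame}) in $\R^d\setminus\Sigma$, and $|Z|>0$ if and only if $\Sigma\ne\emptyset$.

\begin{lemma}\label{lem.affine}
Let $u$ be an entire minimizer with $\Sigma\neq\emptyset$, and let $U_0$ be a component of $\R^d\setminus\Sigma$. If $\nabla^2u=0$ in a nonempty open subset of $U_0$, then $U_0$ is a half-space $\{x\cdot n>h\}$ and $u=a(x\cdot n-h)$ in $U_0$.
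\end{lemma}

\begin{proof}
By analyticity, $u$ agrees in $U_0$ with an affine map $\ell\not\equiv0$, and $\ell=0$ on $\partial U_0$. Each component of the dense set $\{\ell\ne0\}$ is therefore contained in $U_0$ or disjoint from it. Both cases occur, because $U_0$ and $Z^\circ$ are nonempty. So $\{\ell=0\}$ is a hyperplane and $U_0$ is one of its sides.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.modica}]
Fix $L$. Let $m$ be the supremum of $P(x)$ over all $L$-Lipschitz entire minimizers with $\Sigma\ne\emptyset$ and all $x\notin\Sigma$. It is finite, since $|u|\le L\dist(\cdot,\Sigma)$ and $|\nabla^2u|\le C/\dist(\cdot,\Sigma)$. Suppose that $m>1$.

The function $P$ is scale invariant. We may thus choose minimizers $u_j$ with $\dist(0,\Sigma_j)=1$ and $P_j(0)\to m$. A subsequence converges to an $L$-Lipschitz entire minimizer $u$, smoothly in $B_1$. Hence $P(0)=m$, and $B_1\cap\Sigma=\emptyset$ by analyticity.

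If $\Sigma=\emptyset$, then $u$ is a Lipschitz solution of (\ref{eq.lame}) in $\R^d$. So it is affine, with $Q(\nabla u)=m>1$. Lemma \ref{lem.fill} gives $|Z_j\cap B_2|=0$ for large $j$, which contradicts $\dist(0,\Sigma_j)=1$.

Therefore $\Sigma\ne\emptyset$, and $P\le m$ in $\R^d\setminus\Sigma$. By Lemma \ref{lem.sub} and the strong maximum principle, $\nabla^2u=0$ in $B_1$. By Lemma \ref{lem.affine}, after a rigid motion,
\[
u=ax_d\ \text{ for }x_d>0,\qquad Q(a\otimes e_d)=m,\qquad\{x_d=0\}\subset\Sigma.
\]
The conservation law now gives information about the lower half-space. By (\ref{est.Tdd}), the function $\T_{dd}+m-1$ vanishes for $x_d>0$ and is at least $(m-1)\one_Z$ for $x_d<0$. Take $X=(4-|x_d|)^+\eta(x'/\rho)e_d$ in (\ref{eq.cons}), where $\eta\ge0$ is a cut-off function equal to $1$ on the unit ball. Since $\int\partial_dX^d=0$,
\begin{align*}
(m-1)\big|Z\cap\{|x'|<\rho,\ |x_d|<4\}\big|&\le\int(\T_{dd}+m-1)\partial_dX^d\\
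&=-\sum_{l<d}\int\T_{dl}\partial_lX^d\le C\rho^{d-2}.
\end{align*}
For large $\rho$, this cylinder contains at least $c\rho^{d-1}$ disjoint balls of radius $4$. So there are points $y_i\in\{x_d=0\}$ with $|Z\cap B_4(y_i)|\to0$.

By Lemma \ref{lem.compact}, a subsequence of $u(y_i+\cdot)$ converges to a minimizer whose zero set is null in $B_4$. This limit is analytic in $B_4$, so it equals $ax_d$ there. Lemma \ref{lem.fill} gives $|Z\cap B_2(y_i)|=0$ for large $i$. This is impossible because $y_i\in\Sigma$. Hence $m\le1$.
\end{proof}

\subsection{The half-space theorem and convexity}

\begin{proof}[Proof of Theorem \ref{thm.liouville}(i)]
Let $x\in\Omega$ and $\rho=\dist(x,Z)$. In $B_\rho(x)$ we have $1-P\ge0$ and $-\Delta(1-P)\ge c|\nabla^2u|^2$. Green's representation in this ball and the interior estimate for $\nabla^2u$ give
\[
1-P(x)\ge c\rho^2\fint_{B_{\rho/2}(x)}|\nabla^2u|^2\ge c\rho^2|\nabla^2u(x)|^2\ge c|u(x)|^2|\nabla^2u(x)|^2.
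\]
Together with (\ref{est.Tdd}), this shows that $\T_{dd}\ge0$ and $|\T_{dl}|\le C\T_{dd}^{1/2}$ for $l<d$.

We may assume that $u=0$ for $x_d\le0$. Let $t>0$ and $\eta\in C_c^\infty(\R^{d-1})$. Testing (\ref{eq.cons}) with $X=(t-|x_d|)^+\eta(x')^2e_d$, we get
\[
\int_{\{0<x_d<t\}}\T_{dd}\,\eta^2\le Ct\int_{\{0<x_d<t\}}\T_{dd}^{1/2}|\eta||\nabla\eta|.
\]
By the Cauchy--Schwarz inequality, the left-hand side is at most $Ct^3\int_{\R^{d-1}}|\nabla\eta|^2$. Since $d-1\le2$, there are functions $\eta$ equal to $1$ on any given ball with arbitrarily small Dirichlet integral. Hence $\T_{dd}=0$, which means that $\nabla'u=0$ and $P=1$ in $\Omega$.

So $u$ depends only on $x_d$, and by (\ref{eq.lame}) it is affine on each maximal interval where it does not vanish. Such an interval has a left endpoint, at which $u=0$, and therefore has no right endpoint. Thus $u=a(x_d-h)^+$, and $Q(a\otimes e_d)=P=1$.
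\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.liouville}(ii)]
Let $Z_0$ be a component of $Z^\circ$, and note that $\partial Z_0\subset\overline\Omega$. Suppose $Z_0$ is not convex. Any two of its points are joined by a polygonal path in $Z_0$. So there are points $p_1,p_2,p_3$, not on a line, such that $[p_1,p_2]$ and $[p_2,p_3]$ lie in $Z_0$, while $[p_1,p_3]$ meets $\overline\Omega$. Move $p_1$ and $p_3$ slightly away from $p_2$ along their sides. The resulting open triangle $\Delta$ meets $\Omega$, and the two sides at $p_2$ still lie in $Z_0$.

Let $\ell$ be an affine function that vanishes on the third side and is positive in $\Delta$. For suitable small $t,\e>0$, the function $q=\ell+\e|x|^2-t$ is negative on the third side and positive somewhere in $\Delta\cap\Omega$. Put $f=(q^+)^3$. Then $f=0$ near the third side and $\T=0$ near the other two. Hence (\ref{eq.cons}), with $X$ equal to $\nabla f$ times a cut-off function, gives
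\[
\int_\Delta\T:\nabla^2f=0.
\]
We have $\nabla^2f\ge6\e(q^+)^2I$, and the symmetric part of $\T$ is nonnegative by Theorem \ref{thm.modica}. Therefore $\tr\T=0$ in the nonempty open set $\Delta\cap\Omega\cap\{q>0\}$. By (\ref{def.T}), both $\nabla u=0$ and $P=1$ in this set, which contradicts (\ref{def.P}).
\end{proof}

\section{Flat Free Boundaries}

Condition (\ref{cond}) is not needed in this section. All functions $u$ are $L$-Lipschitz almost minimizers. Our goal is the following statement.

\begin{proposition}\label{prop.flat}
Let $u_j$ be $L$-Lipschitz almost minimizers in $B_1$ with $K_j\to0$, converging uniformly to a half-space solution $ax_d^+$. Then, for large $j$, the set $\Omega_j$ agrees in $B_{1/8}$ with the region above a $C^{1,1/4}$ graph. Moreover, $u_j$ is $C^{1,1/4}$ up to this graph, and $Q(\nabla u_j)=1$ on it.
\end{proposition}

\subsection{Excess quantities and properties}
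Call a pair $(a,n)$ \emph{admissible} if $|n|=1$ and $Q(a\otimes n)=1$, and define
\[
E(x,r;a,n)=r^{-d}\int_{B_r(x)}Q(\nabla u-\one_\Omega\,a\otimes n).
\]
Let $Q(\cdot,\cdot)$ be the symmetric bilinear form of $Q$. For any $v\in H^1$ we have, almost everywhere,
\begin{equation}\label{eq.calib}
Q(\nabla v)+\one_{\{v\ne0\}}=\one_{\{v\ne0\}}Q(\nabla v-a\otimes n)+2Q(a\otimes n,\nabla v).
\end{equation}
The integral of the last term depends only on boundary values. So an almost minimizer of $J$ almost minimizes the excess.

We say that $B_r(x)$ is \emph{$\e$-flat} with respect to an admissible pair $(a,n)$ if
\[
u(x)=u(x-\tfrac34rn)=0,\qquad E(x,r;a,n)\le\e^2,\qquad Kr^{1/2}\le\e^2.
\]

\begin{lemma}\label{lem.profile}
For each $\delta>0$ there is $\e(\delta)>0$ with the following property. Suppose $B_r(x)$ is $\e(\delta)$-flat with respect to $(a,n)$, and let $|y-x|\le r/2$. If $(y-x)\cdot n\le-\delta r$, then $u(y)=0$. If $(y-x)\cdot n\ge\delta r$ and $x\in\partial\Omega$, then $u(y)\ne0$.
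\end{lemma}

\begin{proof}
Normalize $x=0$, $r=1$ and $n=e_d$, and take a sequence of counterexamples with $\e\to0$. By Lemma \ref{lem.compact}, a limit satisfies $\nabla u=\one_\Omega\,a\otimes e_d$ and $u(0)=0$. So $u=a\varphi(x_d)$ with $\varphi$ nondecreasing and $\varphi(-3/4)=\varphi(0)=0$. Thus $u=0$ for $-3/4<x_d<0$. If $0\in\overline\Omega$, then also $\varphi(t)>0$ for $t>0$. Lemma \ref{lem.compact} and uniform convergence now give a contradiction.
\end{proof}

The next lemma encloses $\Omega$ in a Lipschitz domain, with an error that is quadratic in $\e$.

\begin{lemma}\label{lem.envelope}
Let $0\in\partial\Omega$ and $0<\delta\le1/50$. Suppose $B_1$ is $\e$-flat with respect to $(a,e_d)$, where $\e\le\min\{\e(\delta),\e(1/8)\}$. Then there is a $1$-Lipschitz function $h$ on $\R^{d-1}$, with $|h|\le\delta$ for $|x'|\le1/4$, such that $D=\{x_d>h(x')\}$ satisfies
\[
\Omega\cap B_{1/2}\subset D,\qquad|(D\setminus\Omega)\cap B_{1/4}|\le C\e^2.
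\]
The constant $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Define $h(x')=\inf\{y_d+|x'-y'|:y\in\Omega\cap B_{1/2}\}$. The inclusion holds because $\Omega$ is open, and the bound on $|h|$ follows from Lemma \ref{lem.profile}.

Let $x\in(D\setminus\Omega)\cap B_{1/4}$. There is $y\in\Omega\cap B_{1/2}$ with $x_d-y_d>|x'-y'|$. By Lemma \ref{lem.profile}, $-\delta<y_d<x_d<\delta$, so $|x-y|\le1/8$. The same lemma gives $u(x-\frac3{16}e_d)=0$.

Suppose that $E(x,r;a,e_d)\le\e(1/8)^2$ for all dyadic $r\le1/4$. Then $B_{1/4}(x)$ is $\e(1/8)$-flat. Whenever $B_r(x)$ is $\e(1/8)$-flat, Lemma \ref{lem.profile} gives $u(x-\frac38re_d)=0$, so $B_{r/2}(x)$ is $\e(1/8)$-flat as well. Choose a dyadic $r\le1/4$ with $r/4\le|x-y|\le r/2$. Then $x_d-y_d\ge|x-y|/\sqrt2\ge r/8$, and Lemma \ref{lem.profile} gives $u(y)=0$, a contradiction.

Hence the maximal function of $\one_{B_1}Q(\nabla u-\one_\Omega\,a\otimes e_d)$ exceeds a fixed positive constant at $x$. The weak $(1,1)$ inequality completes the proof.
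\end{proof}

\subsection{Excess decay estimate}

\begin{lemma}\label{lem.decay}
There are $\theta,\e_0\in(0,1/32)$ and $C$ with the following property. Let $x\in\partial\Omega$, and suppose $B_r(x)$ is $\e$-flat with respect to $(a,n)$, where $0<\e\le\e_0$ and $Kr^{1/2}\le\e_0\e^2$. Then $B_{\theta r}(x)$ is $\theta^{1/4}\e$-flat with respect to a pair $(a',n')$ with $|a-a'|+|n-n'|\le C\e$.
\end{lemma}

\begin{proof}
The constants $\theta$ and $C$ are fixed in Step 3 and depend only on $d$ and $\alpha$. Suppose no $\e_0$ works. We obtain counterexamples $u_j$ with $x=0$, $r=1$, pairs $(a_j,e_d)$, $a_j\to a$, $\e_j\to0$ and $K_j/\e_j^2\to0$. Put
\[
f_j=\e_j^{-1}(\nabla u_j-\one_{\Omega_j}a_j\otimes e_d),\qquad B=B_{1/8},\qquad B^+=B\cap\{x_d>0\}.
\]

\emph{Step 1: a linearized limit.} Let $h_j$ and $D_j$ be given by Lemma \ref{lem.envelope}, with $\delta=\delta_j\to0$. The function $w_j=u_j-a_jx_d$ satisfies
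\begin{equation}\label{est.wj}
\int_{D_j\cap B_{1/4}}|\nabla w_j|^2\le C\e_j^2,
\end{equation}
and equals $-a_jh_j$ on the graph of $h_j$. Apply the Poincar\'e and trace inequalities to $w_j(x',h_j(x')+s)$ on $\{|x'|<1/5,\ 0<s<1/10\}$. This gives constants $\bar h_j\to0$ with $\|h_j-\bar h_j\|_{H^{1/2}(\{|x'|<1/5\})}\le C\e_j$.

Let $\phi$ be a standard mollifier supported in the unit ball of $\R^{d-1}$, and set
\[
H_j(y)=\int h_j\big(y'-\tfrac14|y_d|z\big)\phi(z)\,dz,\qquad\Phi_j(y)=y+H_j(y)e_d.
\]
Then $|\nabla'H_j|\le1$ and $|\partial_dH_j|\le1/4$, and $|H_j|\le\delta_j$ in $B$. The maps $\Phi_j$ are uniformly bi-Lipschitz and send $\{y_d>0\}$ onto $D_j$. Define $G_j$ and $U_j$ in $B$ by
\[
H_j=\bar h_j+\e_jG_j,\qquad u_j\circ\Phi_j=a_jy_d^++\e_jU_j.
\]
Since $H_j$ is the usual extension of a trace, $G_j$ is bounded in $H^1(B)$. We have $U_j=0$ for $y_d\le0$, while in $B^+$
\[
W_j:=U_j-a_jG_j=\e_j^{-1}(w_j\circ\Phi_j+a_j\bar h_j).
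\]
By (\ref{est.wj}), $U_j$ is also bounded in $H^1(B)$. Along a subsequence, $W_j\to W$ weakly in $H^1(B^+)$ and strongly in $L^2(B^+)$, where $W$ belongs to
\[
\mathcal W=\{V\in H^1(B^+;\R^d):\ V\text{ is parallel to }a\text{ on }\{y_d=0\}\}.
\]
We may also assume that $\one_{B^+}|\nabla W_j|^2dy$ converges weakly to a finite measure $\mu$.

By Lemma \ref{lem.profile}, for large $j$ we have $f_j=\nabla(W_j\circ\Phi_j^{-1})$ on any compact subset of $B^+$, and $f_j=0$ on any compact subset of $B\cap\{x_d<0\}$. Since $\Phi_j\to\mathrm{id}$ uniformly in $B$, it follows that $f_j\to\one_{B^+}\nabla W$ weakly in $L^2(B)$.

\emph{Step 2: minimality and strong convergence.} Fix $s\in(1/16,1/8)$ with $\mu(\partial B_s)=0$, and let $s<t<1/8$. Let $\zeta$ be a cut-off function in $B_t$, equal to $1$ on $B_s$, with $|\nabla\zeta|\le2/(t-s)$. Let $G^*$ and $U^*$ be Lipschitz in $B$, with $U^*=0$ for $y_d\le0$, and put $V=U^*-aG^*$. Set
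\begin{gather*}
G_j^*=(1-\zeta)G_j+\zeta G^*,\qquad U_j^*=(1-\zeta)U_j+\zeta U^*,\\
\Phi_j^*(y)=y+(\bar h_j+\e_jG_j^*(y))e_d.
\end{gather*}
We have $\e_j\nabla G_j^*=(1-\zeta)\nabla H_j+o(1)$ uniformly. So the maps $\Phi_j^*$ are uniformly bi-Lipschitz for large $j$, they agree with $\Phi_j$ outside $B_t$, and $\nabla\Phi_j^*\to I$ uniformly in $B_s$.

Define a competitor by $v_j\circ\Phi_j^*=a_jy_d^++\e_jU_j^*$ in $B_t$, and $v_j=u_j$ outside $\Phi_j^*(B_t)=\Phi_j(B_t)$. It vanishes on the image of the lower half of $B_t$. In $B_t^+$,
\[
(\nabla v_j-a_j\otimes e_d)\circ\Phi_j^*=\e_j\nabla\big((1-\zeta)W_j+\zeta(U^*-a_jG^*)\big)(\nabla\Phi_j^*)^{-1}.
\]
We use almost minimality in $B_{1/4}$ together with (\ref{eq.calib}), and note that $B_s\subset\Phi_j(B_t)$ for large $j$. This yields
\begin{align*}
\limsup_{j\to\infty}\int_{B_s}Q(f_j)\le{}&\int_{B_s^+}Q(\nabla V)+C\mu(\overline{B_t}\setminus B_s)\\
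&+C\int_{B_t^+\setminus B_s}\Big(|\nabla V|^2+\frac{|V-W|^2}{(t-s)^2}\Big),
\end{align*}
with $C$ independent of $V$ and $t$. By density, this holds for all $V\in\mathcal W$. If $V=W$ outside $B_s$, we may let $t\downarrow s$ and get
\[
\int_{B_s^+}Q(\nabla W)\le\liminf_{j\to\infty}\int_{B_s}Q(f_j)\le\limsup_{j\to\infty}\int_{B_s}Q(f_j)\le\int_{B_s^+}Q(\nabla V).
\]
Thus $W$ minimizes the energy among such $V$. The choice $V=W$ shows that $f_j\to\one_{B^+}\nabla W$ strongly in $L^2(B_s)$.

\emph{Step 3: the new pair.} The constraint defining $\mathcal W$ is preserved by tangential difference quotients, and the system expresses $\partial_d^2W$ through the other second derivatives. Since $\int_{B^+}Q(\nabla W)\le1$, it follows that $\|\nabla W\|_{C^1(B_{1/32}^+)}\le C(d,\alpha)$. The constraint and the natural boundary condition give
\[
\nabla W(0)=a\otimes\xi+b\otimes e_d,\qquad\xi\perp e_d,\qquad Q(a\otimes e_d,\nabla W(0))=0.
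\]
Let $n_j'$ be the unit vector in the direction of $e_d+\e_j\xi$. Choose $t_j>0$ so that $a_j'=t_j(a_j+\e_jb)$ makes $(a_j',n_j')$ admissible. The last identity shows that $t_j=1+o(\e_j)$. Hence $|a_j'-a_j|+|n_j'-e_d|\le C\e_j$ and
\[
a_j'\otimes n_j'=a_j\otimes e_d+\e_j\nabla W(0)+o(\e_j).
\]
By Step 2, for $\theta<1/32$,
\[
\e_j^{-2}E_j(0,\theta;a_j',n_j')\to\theta^{-d}\int_{B_\theta^+}Q(\nabla W-\nabla W(0))\le C\theta^2.
\]
Fix $\theta$ with $C\theta^2<\theta^{1/2}$. By Lemma \ref{lem.profile}, $u_j(-\frac34\theta n_j')=0$ for large $j$. So $u_j$ satisfies the conclusion of the lemma, a contradiction.
\end{proof}

\subsection{Iteration and higher regularity}

\begin{proof}[Proof of Proposition \ref{prop.flat}]
Fix a small $\e>0$ and write $u=u_j$ with $j$ large. By Lemma \ref{lem.compact}, within $B_{1/2}$ we have $\{x_d>\e\}\subset\Omega\subset\{x_d>-\e\}$. Moreover, for each $x\in\partial\Omega\cap B_{1/4}$, the ball $B_{1/4}(x)$ satisfies the hypotheses of Lemma \ref{lem.decay} with the pair $(a,e_d)$.

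These hypotheses persist under iteration. So the ball of radius $r_i=\theta^i/4$ about $x$ is $\theta^{i/4}\e$-flat. The corresponding pair is within $C\theta^{i/4}\e$ of a limit $(a_x,n_x)$. In particular $|a_x-a|+|n_x-e_d|\le C\e$ and
\begin{equation}\label{est.camp}
E(x,r;a_x,n_x)\le C\e^2r^{1/2},\qquad0<r\le1/4.
\end{equation}

Given $y$ with $|y-x|\le1/8$, apply Lemma \ref{lem.profile} at the radius $r_i$ for which $r_{i+1}<2|y-x|\le r_i$. We find that $y\in\Omega$ if $(y-x)\cdot n_x>\tau|y-x|$, and $y\in Z$ if $(y-x)\cdot n_x<-\tau|y-x|$. Here $\tau\le1/10$ if $\e$ is small, and $\tau\to0$ as $|y-x|\to0$. It follows that $\Omega$ agrees in $B_{1/5}$ with the region above a Lipschitz graph, which is differentiable at each point $x$ with normal $n_x$.

Comparing (\ref{est.camp}) at two boundary points $x,y$ at radius $2|x-y|$, and using Lemma \ref{lem.density}, we get $|a_x\otimes n_x-a_y\otimes n_y|\le C|x-y|^{1/4}$. So the graph is $C^{1,1/4}$. In balls contained in $\Omega$, (\ref{est.osc}) holds without the minimum term. Combined with (\ref{est.camp}) at the nearest boundary point, this bounds the mean square oscillation of $\nabla u$ over $\Omega\cap B_r(z)$ by $Cr^{1/2}$, for $z\in\Omega\cap B_{1/6}$ and small $r$. By Campanato's theorem, $\nabla u$ is $C^{1/4}$ up to the graph, with boundary values $a_x\otimes n_x$.
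\end{proof}

\begin{lemma}\label{lem.analytic}
Suppose $u$ has the regularity given by Proposition \ref{prop.flat} near a free boundary point. Suppose also that, for some $\Lambda\ge0$, it is stationary for $J(u)-\Lambda\int|u|^2$ under compactly supported $C^1$ variations of $u$ and of the graph. Then the graph is analytic near that point.
\end{lemma}

\begin{proof}
We use a partial hodograph transform, as in \cite{KNS}. Let the point be $0$ and $\nabla u(0)=a\otimes e_d$. The map $x\mapsto y=(x',a\cdot u(x)/|a|^2)$ is a local $C^{1,1/4}$ diffeomorphism of $\overline\Omega$ onto $\{y_d\ge0\}$. Let $\Phi$ be its inverse and $w=u\circ\Phi-a\Phi^d$. Then $\Phi(y)=y-|a|^{-2}(a\cdot w)e_d$ and $\nabla w(0)=0$, and $w$ is parallel to $a$ on $\{y_d=0\}$.

Conversely, by the same formulas, each small $C^1$ perturbation of $w$ that keeps this boundary constraint defines a variation of $u$. By (\ref{eq.calib}), $w$ is a critical point, under the constraint, of
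\[
\int\Big(Q\big(\nabla w\,(\nabla\Phi)^{-1}\big)-\Lambda|w+a\Phi^d|^2\Big)\det\nabla\Phi\,dy.
\]
The integrand is analytic in $(y,w,\nabla w)$ near the origin, and its Hessian in $\nabla w$ at the origin is $2Q$. Difference quotients and Schauder estimates therefore give $w\in C^\infty$ near $0$, up to $\{y_d=0\}$.

The linearized problem is coercive, so it is elliptic and satisfies the complementing condition. Smooth solutions of analytic boundary value problems with these two properties are analytic up to the boundary \cite[Section 6.7]{Mor}. Hence $\Phi(\{y_d=0\})$ is analytic.
\end{proof}

\section{Regularity of the Free Boundary}

We now assume (\ref{cond}) and $d\le3$.

\subsection{Points with an exterior ball}

\begin{proof}[Proof of Theorem \ref{thm.onesided}]
Suppose $u_j$ are counterexamples with $\delta=1/j$. By Lemma \ref{lem.compact}, a subsequence converges to a minimizer $u$ that vanishes on the lower half of $B_1$ and has $0\in\partial\Omega$. Along some sequence $r_i\to0$, the functions $u(r_i\,\cdot)/r_i$ converge to an entire minimizer. It vanishes on $\{x_d\le0\}$ and has $0$ on its free boundary. By Theorem \ref{thm.liouville}(i), it is a half-space solution $ax_d^+$.

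A diagonal sequence $u_{j(i)}(r_i\,\cdot)/r_i$ has the same limit. By Proposition \ref{prop.flat}, the origin is regular for $u_{j(i)}$ when $i$ is large, a contradiction.

At a point with an exterior ball, the hypothesis holds after rescaling by a small radius. The set of regular points is open by definition. If $x\in\partial Z^\circ$ and $y\in Z^\circ$ is close to $x$, then a point of $\overline\Omega$ nearest to $y$ has an exterior ball and lies within $2|x-y|$ of $x$. This proves density.
\end{proof}

Note that the proof gives the full conclusion of Proposition \ref{prop.flat} near each of these points.

\subsection{Accessible points in the plane}

\begin{proof}[Proof of Theorem \ref{thm.liouville}(iii)]
Let $Z_0$ be the component of $Z^\circ$ containing the open sector, and place the origin on $\partial Z_0$. By part (ii), $Z_0$ is convex. So the sets $\overline{Z_0}/\rho$ decrease, as $\rho\to\infty$, to a closed convex cone $\Gamma\ne\R^2$ with nonempty interior. If $\Gamma$ is a half-plane, part (i) applies. Suppose instead that its opening is less than $\pi$.

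Let $\bar u$ be a limit of $u(\rho\,\cdot)/\rho$ as $\rho\to\infty$. It is an entire minimizer that vanishes on $\Gamma$. Each point of $\partial\Gamma$ is a limit of points of $\partial Z_0/\rho$. By Lemma \ref{lem.compact}, $\partial\Gamma$ is contained in the free boundary of $\bar u$. For the rest of the proof, $\Omega$, $\Sigma$, $P$ and $\T$ refer to $\bar u$.

Let $y\ne0$ lie on one of the two rays of $\partial\Gamma$. Choose coordinates so that the ray lies in $\{x_2=0\}$ and $\Gamma\subset\{x_2\le0\}$. By Theorem \ref{thm.onesided}, $y$ is regular. Hence $\Omega=\{x_2>0\}$ near $y$, the function $\bar u$ is smooth up to this line by linear theory, and $P=Q(\nabla\bar u)=1$ on the line near $y$.

On the line we also have $\bar u=\partial_1\bar u=0$. So (\ref{est.Tdd}) gives $\T_{21}=0$ and $\partial_2\T_{22}=-\partial_2P$ there. The equation $\partial_1\T_{21}+\partial_2\T_{22}=0$ then shows that $\partial_2P(y)=0$. Since $P\le1$ and $P$ is subharmonic, Hopf's lemma gives $P\equiv1$ in a half-disk centered at $y$. By Lemmas \ref{lem.sub} and \ref{lem.affine}, the half-plane $\{x_2>0\}$ is a component of $\R^2\setminus\Sigma$.

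The other ray gives a second half-plane that is a component of $\R^2\setminus\Sigma$. The two boundary lines are not parallel, so these components are distinct but intersect. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.plane}]
Let $0$ be accessible along the curve $\sigma$, and let $u_0$ be a limit of $u(r_j\,\cdot)/r_j$ with $r_j\to0$. It is an entire minimizer with $0$ on its free boundary.

For each integer $N\ge2$, consider the arc of $\sigma/r_j$ from its last point on $\partial B_1$ to its next point on $\partial B_N$. Along a diagonal subsequence, these arcs converge in the Hausdorff metric to connected compact sets $C_N$. These sets share a point $y_0\in\partial B_1$, and $C_N$ contains a point $y_N\in\partial B_N$. For each $y\in C_N$, the function $u_0$ vanishes on $B_{c|y|}(y)$.

Hence $y_0$ and all the balls $B_{cN}(y_N)$ lie in one component of the interior of $\{u_0=0\}$. This component is convex by Theorem \ref{thm.liouville}(ii). Letting $N\to\infty$ along a subsequence on which $y_N/N$ converges, we see that $u_0$ vanishes on a sector with vertex $y_0$. By Theorem \ref{thm.liouville}(iii), $u_0$ is a half-space solution, and its free boundary passes through $0$. Proposition \ref{prop.flat} shows that $0$ is regular.
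\end{proof}

\subsection{Optimal sets for the first eigenvalue}

\begin{proof}[Proof of Theorem \ref{thm.eigen}]
Since $\Lambda(tO)=t^{-2}\Lambda(O)$, after a dilation $O$ minimizes $\Lambda(\cdot)+|\cdot|$ among all quasi-open sets of finite measure. Put $\Lambda=\Lambda(O)$ and normalize $\int|u|^2=1$. Comparison with $\Omega=\{u\ne0\}$ gives $|O\setminus\Omega|=0$. For $r\le1$ and $v\in u+H^1_0(B_r(x))$, comparison with $\{v\ne0\}$ gives
\begin{equation}\label{est.eigen}
\int Q(\nabla v)\ge\big(\Lambda+|\Omega|-|\{v\ne0\}|\big)\int|v|^2.
\end{equation}
It follows that
\[
J(u;B_r(x))\le J(v;B_r(x))+C\Big|\int_{B_r(x)}\big(|v|^2-|u|^2\big)\Big|.
\]

Let $\varphi(r)=\|u\|^2_{H^1(B_r(x))}$. If $J(v;B_r(x))\le J(u;B_r(x))$, the Poincar\'e inequality gives $\|u-v\|_{L^2}^2\le Cr^2(r^d+\varphi(r))$. Hence, in all cases,
\begin{equation}\label{est.quasi}
J(u;B_r(x))\le J(v;B_r(x))+Cr\big(r^d+\varphi(r)\big).
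\end{equation}
Taking $v$ to be the replacement and using interior estimates for $v$ and $\nabla v$, we obtain
\[
\varphi(\rho)\le C\big((\rho/r)^d+r\big)\varphi(r)+Cr^d,\qquad0<\rho<r\le1.
\]
The standard iteration \cite[Chapter III, Lemma 2.1]{Gi} gives $\varphi(r)\le Cr^{d-1/2}$, uniformly in $x$. By (\ref{est.quasi}), $u$ is an almost minimizer in every unit ball, with a uniform constant.

Lemma \ref{lem.lip} shows that $u$ is globally Lipschitz, so $\Omega$ is open. Since $|\Omega|<\infty$, Lemma \ref{lem.density} shows that $\Omega$ is bounded. By the proofs of Theorems \ref{thm.onesided} and \ref{thm.plane}, the conclusion of Proposition \ref{prop.flat} holds near each of the points in question.

Finally, by (\ref{est.eigen}), replacing $u$ by $v$ changes $J-\Lambda\int|\cdot|^2$ by at least
\[
\big(|\Omega|-|\{v\ne0\}|\big)\Big(\int|v|^2-1\Big).
\]
This product is of second order along a $C^1$ variation. So $u$ is stationary in the sense of Lemma \ref{lem.analytic}, and the boundary is analytic near these points.
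\end{proof}

\end{document}
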